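\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exe}[thm]{Example}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\LR}{\Lambda_{\bR}}
\newcommand{\bL}{\overline{\Lambda}}
\newcommand{\ep}{\varepsilon}
\newcommand{\HL}{\mathrm{HL}}
\newcommand{\Kh}{\widetilde{\mathrm{Kh}}_{\mathrm{odd}}}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\mm}{m}

\title{Lattice homology for links and odd Khovanov homology}
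\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Lee--Rasmussen theory for odd Khovanov homology. We prove that the sublevel sets of the piecewise linear interpolation of a Goeritz form are link invariants up to suspension. This extends N\'emethi's lattice homology from plumbing trees to all links, and the result is the target of a spectral sequence starting at odd Khovanov homology. From these spaces we extract correction terms, a concordance homomorphism and a slice genus bound. As applications, we show that the defect of a positive definite Goeritz form is a concordance invariant, and we obtain elementary proofs of Donaldson's theorem for double branched covers of $S^4$ along connected surfaces and of the Milnor conjecture.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Khovanov's categorification of the Jones polynomial~\cite{khovanov} became a tool of four-dimensional topology through the work of Lee and Rasmussen. Lee~\cite{lee} deformed the Khovanov complex into one whose homology is classical, and Rasmussen~\cite{rasmussen} read off a concordance invariant from the position of the surviving generators. This gave a combinatorial proof of the Milnor conjecture, which Kronheimer and Mrowka~\cite{KM} had established by gauge theory.

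Ozsv\'ath, Rasmussen and Szab\'o~\cite{ORS} found a second categorification, \emph{odd Khovanov homology}, while looking for an integral form of the spectral sequence to the Heegaard Floer homology of the double branched cover $\Sigma_2(L)$ of a link $L$~\cite{OS05}. Integral spectral sequences have since been built by Scaduto~\cite{scaduto} with instantons and by Qiu and Ye~\cite{qiuye} with monopoles. One therefore expects an odd version of Rasmussen's construction to produce something like the correction terms of $\Sigma_2(L)$. Correction terms are strong enough to imply Donaldson's diagonalization theorem~\cite{donaldson,OS03}, a result that has stayed out of reach of the even theory.

Much of the even theory now has an odd counterpart. Putyra~\cite{putyra} gave a description by cobordisms, Naisse--Putyra~\cite{NP} and Schelstraete--Vaz~\cite{SV} extended the theory to tangles, and Migdail--Wehrli~\cite{MW} proved functoriality up to sign. Lee's deformation has no evident counterpart: if a merge identifies two anticommuting variables, then twice their square vanishes. Daemi's plane Floer homology~\cite{daemi} has served as a substitute~\cite{SVZ}. It is defined by abelian gauge theory over a Novikov ring, and Daemi announced concordance homomorphisms coming from its homological filtration.

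For boundaries of definite plumbing trees there is a combinatorial model of Floer homology, namely N\'emethi's \emph{lattice homology}~\cite{nemethi}. It is the homology of the sublevel sets of a quadratic function on a cubical lattice. Its homotopy type is studied in~\cite{niemicolvin}, and Zemke~\cite{zemke} identified it with Heegaard Floer homology. These manifolds are double branched covers of arborescent links, and the construction relies on the graph being a tree.

\smallskip

In this paper we define lattice homology for every link, and we show that it plays the role of Lee's deformation for odd Khovanov homology.

\subsection*{Main results and structure of the paper}

The Goeritz form of a link diagram is a signed sum of squares $Q(x)=\sum_e \ep_e\ell_e(x)^2$ on a lattice $\Lambda$, with one term for each crossing. In Section~\ref{sec:goeritz} we replace each square by the piecewise linear function that agrees with it on the integers. Adding a linear term gives a function $F_\xi$ on $\Lambda\otimes\bR$ for each characteristic vector $\xi$.

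In Section~\ref{sec:invariant} we prove that the sublevel sets of $F_\xi$ are link invariants up to homotopy and suspension (Theorem~\ref{thm:invariance}). The key point is a star--triangle identity for the interpolated squares. For plumbing trees we recover N\'emethi's spaces.

In Section~\ref{sec:correction} we define correction terms $d(L,\xi)$ as the minimax values of $F_\xi$, following Viterbo's work on generating functions~\cite{viterbo}. For knots they are additive, they change sign under mirroring, and they vanish on a metabolizer if the knot is slice. In particular they give a concordance homomorphism (Theorem~\ref{thm:concordance}), which is an analogue of the one of Manolescu and Owens~\cite{MO}. One consequence can be stated in classical terms: \emph{if a knot has a positive definite Goeritz form $Q$ of rank $r$, then the defect}
\[
\min\{Q(\xi) \mid \xi\in\Lambda \text{ characteristic}\}-r
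\]
\emph{depends only on its concordance class} (Corollary~\ref{cor:defect}). For alternating diagrams and plumbing trees this follows from Heegaard Floer theory. For a general diagram, the inequality of~\cite{OS03} bounds the defect from one side only. We also deduce Donaldson's obstruction to sliceness, and his theorem for double covers of $S^4$ branched along connected surfaces (Theorem~\ref{thm:donaldson}). These last two statements are known, but as far as we know all earlier proofs use gauge theory or holomorphic curves.

In Section~\ref{sec:genus} we use a central symmetry of $F_\xi$. In the Gordon--Litherland formula for the signature, we replace the number of negative eigenvalues by the Borsuk--Ulam index of a sublevel set, in the spirit of Givental's nonlinear Maslov index~\cite{givental}. The result is a concordance invariant $\vartheta$ that bounds the slice genus and is sharp on positive knots (Theorem~\ref{thm:genus} and Proposition~\ref{prop:positive}). Its definition is modelled on Baraglia's Seiberg--Witten invariant $\theta$~\cite{baraglia}.

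In the last section we construct a spectral sequence from reduced odd Khovanov homology to lattice homology, for every link of non-zero determinant (Theorem~\ref{thm:spectral}). The earlier sections do not depend on it. We do not know whether $d(L,\xi)$ always equals the Heegaard Floer correction term, and we do not address functoriality. All surfaces and concordances are smooth.

\section{Goeritz functions}\label{sec:goeritz}

We recall the Goeritz lattice of a diagram, following~\cite{GL}, and we introduce the function that we will study.

\subsection{Goeritz lattices}

Let $D$ be a plane diagram, possibly disconnected, of an oriented link $L$. Colour its regions as a checkerboard, with the unbounded region white. Let $V$ be the set of black regions and $E$ the set of crossings. We regard $e\in E$ as an edge between the two black regions $u,v$ that meet there, orient it arbitrarily, and put $\ell_e(x):=x_u-x_v$. This is a linear form on
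\[
\Lambda:=\bZ^V/\bZ(1,\dots,1),\qquad r:=\operatorname{rank}\Lambda,\qquad \LR:=\Lambda\otimes\bR.
\]
We write $1_v\in\Lambda$ for the basis vector of $v\in V$. Put $\ep_e:=+1$ if the $0$-resolution of $e$ keeps its two black corners apart, and $\ep_e:=-1$ if it joins them. Here the $0$-resolution of a positive crossing is the oriented one. This gives a partition $E=E_+\sqcup E_-$. The \emph{Goeritz form} is
\[
Q(x,y):=\sum_{e\in E}\ep_e\,\ell_e(x)\ell_e(y),\qquad Q(x):=Q(x,x).
\]
We write $\sig Q$ for its signature and $i=i(D)$ for its number of negative eigenvalues. If $D$ is connected, then $Q$ presents $H_1(\Sigma_2(L))$, so that its radical has rank $\nu(L):=b_1(\Sigma_2(L))$.

Let $\bL$ be the quotient of $\Lambda$ by the radical, and let $H(D):=\bL^*/\bL$, with its $\bQ/\bZ$-valued linking form. A vector $\xi\in\LR$ is \emph{characteristic} if $Q(\xi,\lambda)\in Q(\lambda)+2\bZ$ for all $\lambda\in\Lambda$. Let $\cS(D)$ be the set of characteristic vectors modulo $2\Lambda$ and the real radical. It indexes the torsion spin$^c$ structures on $\Sigma_2(L)$. If $H(D)$ has odd order, as it does for a knot, then $\xi\mapsto[\xi]$ identifies $\cS(D)$ with $H(D)$.

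\subsection{Interpolation}

Let $p:\bR\to\bR$ be the $1$-periodic function equal to $t(1-t)$ on $[0,1]$. It is even. The function
\[
\beta(t):=t^2-t+p(t)
\]
is piecewise linear. It vanishes on $[0,1]$ and has slope $2\lfloor t\rfloor$.

\begin{defn}
The \emph{Goeritz function} of a characteristic vector $\xi$ is
\[
F_\xi(x):=Q\bigl(x-\tfrac{\xi}{2}\bigr)+\sum_{e\in E}\ep_e\,p(\ell_e(x))-\frac{\sig Q}{4},\qquad x\in\LR.
\]
For $c\in\bR$ we put $X_c=X_c(D,\xi):=\{x\in\LR\mid F_\xi(x)<c\}$.
\end{defn}

Replacing $\xi$ by $\xi+2\lambda$ translates $F_\xi$ by $\lambda\in\Lambda$, so only the class of $\xi$ in $\cS(D)$ matters. Passing to the mirror diagram replaces $F_\xi$ by $-F_\xi$. Adding a crossingless circle in the unbounded region adds a variable on which $F_\xi$ does not depend. For a connected sum, the function is $(F_1\oplus F_2)(x_1,x_2):=F_1(x_1)+F_2(x_2)$.

The hyperplanes $x_u-x_v\in\bZ$, for all pairs $u\neq v$, cut $\LR$ into simplices with vertices in $\Lambda$. Call this triangulation $\cT$. The function $F_\xi$ is affine on each simplex, and
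\begin{equation}\label{eq:vertices}
F_\xi(\lambda)=\tfrac14\bigl(Q(\xi-2\lambda)-\sig Q\bigr)\in F_\xi(0)+2\bZ\qquad\text{for }\lambda\in\Lambda .
\end{equation}
By linearly decreasing the barycentric coordinates of the vertices where $F_\xi\geq c$, we see that $X_c$ deformation retracts onto the full subcomplex spanned by $X_c\cap\Lambda$.

\subsection{Orientations}\label{ssec:orient}

The winding number of $D$ around a black region $v$ is odd, say $2w_v+1$. This defines $w\in\Lambda$. We have $\ell_e(w)=0$ if the oriented resolution of $e$ joins its black corners, and $\ell_e(w)=\pm1$ otherwise. The corners of the first kind are those where the orientation of the boundary of a black region switches, so each region has an even number of them. It follows that $w$ is characteristic. Put
\[
\mu:=\sum_{\ell_e(w)\neq0}\ep_e=n_+-|E_-|,
\]
where $n_+$ is the number of positive crossings. For connected $D$, the formula of Gordon and Litherland~\cite{GL} reads $\sigma(L)=\sig Q-\mu$, with positive knots having negative signature. Since $p(1/2)=1/4$, this means
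\begin{equation}\label{eq:fixedvalue}
F_w(w/2)=-\sigma(L)/4 .
\end{equation}
As $p$ is even and periodic, $F_w$ is invariant under the involution $x\mapsto w-x$.

\subsection{Bands}

\begin{lem}\label{lem:bands}
Let $L$ be a link with finitely many disjoint bands attached. There is a diagram $D$ of $L$ such that surgery on any $k$ of the bands gives a connected diagram $D'$ with the same crossings. Its lattice is a sublattice $\Lambda'\subset\Lambda$ of corank $k$, and its forms $\ell_e$ and signs $\ep_e$ are those of $D$. If the bands are compatible with the orientation, then $w'=w$.
\end{lem}

\begin{proof}
Shrink each band along its core until it is a small flat rectangle, dragging $L$ along. Project so that the bands lie in disjoint discs, each of which meets the diagram only in the two arcs to which the band is attached. If a band lies in a black region, push a finger of $L$ over its whole disc, which reverses the colours there. After further finger moves, the part of the diagram outside the discs is connected. Then all the surgered diagrams are connected, and so their black regions are discs. Each surgery therefore joins two distinct black regions $u$ and $v$, which amounts to imposing $x_u=x_v$. An oriented surgery does not change winding numbers.
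\end{proof}

\section{Link invariant}\label{sec:invariant}

We show that the family $X=(X_c)_{c\in\bR}$ changes at most by a suspension under a Reidemeister move.

An \emph{equivalence} $X\simeq X'$ of increasing families of spaces is a zigzag of maps that commute with the inclusions and are homotopy equivalences for each $c$. We write $\Sigma$ for the unreduced suspension, with $\Sigma\emptyset=S^0$. An involution of a space extends to its suspension by exchanging the poles. We will use two standard facts.
\begin{itemize}
\item[(T1)] If $M$ is a manifold and an open set $O\subset M\times\bR$ meets each line $\{m\}\times\bR$ in a non-empty interval, then $O\to M$ is a homotopy equivalence. Indeed, a partition of unity gives a section.
\item[(T2)] Let $A$ and $B$ be contractible, and either open in $A\cup B$ or manifolds glued along their boundary. Then the maps from the double mapping cylinder of $A\leftarrow A\cap B\rightarrow B$ to $A\cup B$ and to $\Sigma(A\cap B)$ are homotopy equivalences.
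\end{itemize}
All these maps are natural. Those in (T2) are equivariant for any involution that exchanges $A$ and $B$.

\subsection{The star--triangle identity}

For real numbers $t,x_1,x_2,x_3$, put $s:=t-x_1-x_2+x_3$. Then
\begin{equation}\label{eq:quadstar}
(t-x_1)^2+(t-x_2)^2-(t-x_3)^2=s^2+(x_1-x_2)^2-(x_1-x_3)^2-(x_2-x_3)^2 .
\end{equation}
The following lemma says that this identity survives interpolation, after minimizing over $t$.

\begin{lem}\label{lem:star}
For fixed $x_1,x_2,x_3$, the function
\begin{multline*}
G(t):=s^2-s+p(t-x_1)+p(t-x_2)-p(t-x_3)\\
-p(x_1-x_2)+p(x_1-x_3)+p(x_2-x_3)
\end{multline*}
is first non-increasing and then non-decreasing, and its minimum is $0$.
\end{lem}

\begin{proof}
As a function of $s$, $G$ does not change if we add an integer to one $x_j$, add the same real number to all of them, or exchange $x_1$ and $x_2$. So we can assume $x_3=0$ and $0\leq x_1\leq x_2<1$. Since $u^2+p(u)=|u|$ on $[-1,1]$, equation~\eqref{eq:quadstar} gives
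\[
G(t)=\beta(t-x_1)+\beta(t-x_2)-\beta(t)+2x_1 .
\]
The slope is $2(\lfloor t-x_1\rfloor+\lfloor t-x_2\rfloor-\lfloor t\rfloor)$, and $\lfloor t-x_2\rfloor-\lfloor t\rfloor\in\{-1,0\}$. Thus the slope is at most $0$ for $t<1+x_1$, and at least $0$ for $t>1+x_1$. Finally, $G(1+x_1)=0+0-2x_1+2x_1=0$.
\end{proof}

\subsection{Reidemeister moves}

Removing a white monogon deletes an edge with $\ell_e=0$. Removing a white bigon deletes two parallel edges of opposite signs. Neither changes $F_\xi$. Every other move, read in the appropriate direction, turns $D$ into a diagram $D'$ by removing a black monogon, bigon or triangle $v$. We write $t:=x_v$, and we use primes for the objects attached to $D'$.

\begin{lem}\label{lem:RIII}
Suppose $v$ is a triangle or a monogon. There is a bijection $\xi\mapsto\xi'$ from $\cS(D)$ to $\cS(D')$ such that $X(D,\xi)\simeq\Sigma^{i-i'}X(D',\xi')$, where $i-i'\in\{0,1\}$.
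\end{lem}

\begin{proof}
For a third Reidemeister move, $v$ is joined to three vertices $1,2,3$, not necessarily distinct, by edges of signs $\ep,\ep,-\ep$. The move replaces them by edges $12$, $13$, $23$ of signs $\ep,-\ep,-\ep$. A first Reidemeister move gives the same formulas with $x_1=x_2=x_3$.

Let $x'$ be obtained from $x$ by forgetting $t$. By~\eqref{eq:quadstar}, the coordinates $(x',s)$ give a splitting $\Lambda=\Lambda'\oplus\bZ$ with $Q(x)=Q'(x')+\ep s^2$. So $\xi$ is characteristic if and only if $\xi'$ is characteristic and $s(\xi)$ is odd, which gives the bijection. Adding an even multiple of $1_v$ to $\xi$, we can assume $s(\xi)=1$. Since $\sig Q=\sig Q'+\ep$, we obtain
\[
F_\xi(x)=F'_{\xi'}(x')+\ep\,G(t).
\]

Suppose $\ep=+1$, so that $i=i'$. By Lemma~\ref{lem:star}, the set $X_c$ projects onto $X'_c$ and the fibres are intervals. We conclude by (T1).

Suppose $\ep=-1$, so that $i=i'+1$. Put
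\[
A:=\{(x',t)\mid \max_{u\geq t}F_\xi(x',u)<c\},\qquad B:=\{(x',t)\mid \max_{u\leq t}F_\xi(x',u)<c\}.
\]
These sets are open, and contractible by (T1). By Lemma~\ref{lem:star} we have $A\cup B=X_c$ and $A\cap B=X'_c\times\bR$. We conclude by (T2).
\end{proof}

\begin{lem}\label{lem:RII}
The same conclusion holds if $v$ is a bigon.
\end{lem}

\begin{proof}
Here $v$ is joined to vertices $1$ and $2$ by edges of signs $+1$ and $-1$. The move deletes $v$ and identifies $1$ with $2$. If these two vertices already coincide, then $Q$ and $F_\xi$ do not depend on $t$, and $X_c=X'_c\times\bR$.

Otherwise put $y:=x_2-x_1=Q(1_v,x)$. The vectors $1_v$ and $1_2$ span a unimodular plane of signature $0$. Its orthogonal complement maps isometrically onto $\Lambda'=\{y=0\}/\bZ 1_v$. This gives the bijection and shows that $i=i'+1$. Since $Q(1_v)=0$, the integer $y(\xi)$ is even, and we can assume that it is zero. Then $\xi'$ is the image of $\xi$, and
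\[
F_\xi(x)=F'_{\xi'}(x')\quad\text{on }\{y=0\},\qquad
\frac{\partial F_\xi}{\partial t}=2\bigl(\lfloor t-x_1\rfloor-\lfloor t-x_2\rfloor\bigr).
\]
This slope is periodic in $t$, has mean $2y$, and does not change sign. So for $y\neq0$ the set $X_c$ meets each $t$-line in a half-line. By (T1), the manifolds $A:=X_c\cap\{y\geq0\}$ and $B:=X_c\cap\{y\leq0\}$ have contractible interiors, and so they are contractible. Their common boundary is $X'_c\times\bR$, and we conclude by (T2).
\end{proof}

\begin{thm}[\emph{Invariance}]\label{thm:invariance}
Let $D$ and $D'$ be diagrams of isotopic oriented links. There is a bijection $\xi\mapsto\xi'$ from $\cS(D)$ to $\cS(D')$ such that, for $n$ large,
\[
\Sigma^{n-i(D)}X(D,\xi)\simeq\Sigma^{n-i(D')}X(D',\xi').
\]
The same bijection works for the mirror diagrams, and it is an isometry $H(D)\cong H(D')$ when these groups have odd order. It sends $w$ to $w'$, and for this class the equivalence commutes with the involutions.
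\end{thm}

\begin{proof}
The equivalence follows from Lemmas~\ref{lem:RIII} and~\ref{lem:RII}. Each bijection comes from splitting off a unimodular or null summand, and is unaffected by reversing all the signs. Winding numbers of the surviving regions do not change, so $w$ goes to $w'$. Normalizing $w$ by an element of $2\Lambda$ conjugates the involution by a translation. The involution commutes with $x\mapsto x'$, and it exchanges $A$ and $B$ whenever these occur.
\end{proof}

We can now write $\cS(L)$ and $H(L)$.

\subsection{Lattice homology}

\begin{defn}
Let $L$ have non-zero determinant, and let $N\geq1$. The \emph{lattice homology} of $L$ modulo $U^N$ is the graded $\bZ[U]/(U^N)$-module
\[
\HL^N_g(L):=\bigoplus_{\xi\in\cS(L)}\ \bigoplus_{c\in F_\xi(0)+1+2\bZ}H_{g+i}(X_c,X_{c-2N};\bZ),
\]
where $U$ acts by the inclusions $X_c\subset X_{c+2}$.
\end{defn}

The moves above preserve the coset $F_\xi(0)+2\bZ$, so this is a link invariant by Theorem~\ref{thm:invariance}.

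To justify the name, let $\Gamma$ be a tree with integer weights $m_v$ such that the form $\sum_v m_vx_v^2-2\sum_{uv\in\Gamma}x_ux_v$ is positive definite. Give its edges the sign $+1$, and join each vertex $v$ to a new vertex by edges whose signs add up to $m_v-\deg v$. This signed graph is planar, so it comes from a diagram $D_\Gamma$. Setting the new coordinate to zero identifies $Q$ with the form above. N\'emethi's space $S_c$ is the union of the unit cubes of $\bR^\Gamma$, of all dimensions, whose vertices lie in $X_c$.

\begin{prop}
For $D_\Gamma$, the inclusion $S_c\subset X_c$ is a homotopy equivalence.
\end{prop}

\begin{proof}
It suffices to show that for each closed cube $\square$, the sets $\square\cap S_c$ and $\square\cap X_c$ are both empty or both contractible. This is clear for a vertex. Otherwise, since $\Gamma$ is a tree, some coordinate $x_v$ that varies on $\square$ is adjacent to at most one other such coordinate. Then $\partial F_\xi/\partial x_v$ takes at most two values on $\square$, and these are consecutive even integers. So $F_\xi$ is monotone in $x_v$ on $\square$, and both sets deformation retract onto their intersections with the same facet. We conclude by induction on the dimension.
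\end{proof}

\section{Correction terms}\label{sec:correction}

We isolate one homology class for each $\xi$, which is the analogue of Lee's generator, and we record the level at which it appears. In this section homology has coefficients in a fixed field.

\subsection{Minimax values}

Call a function $F$ on a real vector space $W$ \emph{admissible} if, in suitable affine coordinates $(y_+,y_-,y_0)$,
\[
F=|y_+|^2-|y_-|^2+\varphi
\]
with $\varphi$ bounded and Lipschitz. Its \emph{index} is $i:=\dim y_-$, and it is \emph{non-degenerate} if $\dim y_0=0$. Goeritz functions are admissible.

For $c\ll0$, the norm $|y_-|$ is large on $\{F<c\}$, so that $F$ decreases there when $y_-$ is scaled up. By (T1), the inclusion $\{F<c\}\subset\{y_-\neq0\}$ is then a homotopy equivalence. Thus $H_*(W,\{F<c\})$ is one-dimensional for $c\ll0$. It is generated by a large disc in any maximal negative definite subspace. For arbitrary $c$, let $\omega_c\in H_i(W,\{F<c\})$ be the image of this generator. The \emph{minimax value} is
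\[
\mm(F):=\inf\{c\mid\omega_c=0\}.
\]
It is monotone in $F$ and vanishes for $\varphi=0$. Hence it is finite, and continuous for the uniform norm. If $i=0$, it is the infimum of $F$.

\begin{lem}[Cf. \cite{viterbo}]\label{lem:viterbo}
For non-degenerate admissible functions we have $\mm(-F)=-\mm(F)$ and $\mm(F_1\oplus F_2)=\mm(F_1)+\mm(F_2)$.
\end{lem}

\begin{proof}
By continuity we can assume that $F$ is a smooth Morse function with $\nabla\varphi$ bounded. Its critical points, and the gradient lines between them, lie in a compact set. Its Morse complex is finite-dimensional and filtered by $F$, and its homology is one-dimensional. The number $\mm(F)$ is the filtration level of the generator. Over a field, such a complex is the filtered direct sum of an acyclic complex and a line at level $\mm(F)$. The complex of $-F$ is the dual one, and that of $F_1\oplus F_2$ is the tensor product.
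\end{proof}

\begin{lem}\label{lem:restrict}
Let $F$ be admissible of index $i$. Let $W'\subset W$ be a subspace of codimension $k$ such that $F':=F|_{W'}$ is admissible of index $i'$.
\begin{enumerate}
\item If $i'=i$, then $\mm(F)\leq\mm(F')$.
\item If $i'=i-k$, then $\mm(F')\leq\mm(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend a maximal negative definite subspace $P'$ of $W'$ to a maximal negative definite subspace $P$ of $W$. Then $P\cap W'=P'$. In the first case $P=P'$, so the inclusion sends $\omega'_c$ to $\omega_c$. In the second case $P$ is transverse to $W'$. So the intersection map
\[
H_i(W,\{F<c\})\to H_{i-k}(W',\{F'<c\}),
\]
given by the Thom class of $W'$, sends $\omega_c$ to $\pm\omega'_c$.
\end{proof}

\subsection{Concordance}

\begin{defn}
The \emph{correction term} of $L$ at $\xi\in\cS(L)$ is $d(L,\xi):=\mm(F_\xi)$. For a knot $K$ we put $\delta(K):=d(K,0)$, where $0\in H(K)=\cS(K)$.
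\end{defn}

\begin{prop}\label{prop:dprops}
The correction terms are link invariants. They do not change under split union with an unknot, and they vanish for unlinks. For links of non-zero determinant, they change sign under mirroring and they add under connected sum. If $Q$ is positive definite, then
\begin{equation}\label{eq:definite}
d(L,\xi)=\min_{\lambda\in\Lambda}\frac{Q(\xi-2\lambda)-r}{4}.
\end{equation}
\end{prop}

\begin{proof}
We have $H_i(\LR,X_c)=\widetilde H_{i-1}(X_c)$, so invariance follows from Theorem~\ref{thm:invariance}. A split unknot adds a dummy variable, and $F_\xi=0$ for a crossingless diagram. The next claims are Lemma~\ref{lem:viterbo}. If $Q$ is positive definite, then $F_\xi$ attains its minimum at a vertex of $\cT$, and we use~\eqref{eq:vertices}.
\end{proof}

\begin{rem}
A connected alternating diagram can be coloured so that $E=E_+$. By~\cite[Theorem~3.4]{OS05}, the right side of~\eqref{eq:definite} is then the Heegaard Floer correction term of $\Sigma_2(L)$, suitably oriented.
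\end{rem}

\begin{lem}\label{lem:ribbon}
Suppose a knot $K'$ is obtained by $k$ band surgeries from the split union of a knot $K$ and a $k$-component unlink. There are an isotropic subgroup $I\subset H(K')$ and an isometry $I^\perp/I\cong H(K)$ such that $d(K',\xi)=d(K,\xi\bmod I)$ for all $\xi\in I^\perp$.
\end{lem}

\begin{proof}
Take $D$ and $D'$ as in Lemma~\ref{lem:bands}. The radical of $\Lambda$ has rank $k$, while $\Lambda'\subset\Lambda$ is non-degenerate of corank $k$. So $\LR'$ is a complement of the radical, the two forms have the same index and signature, and $\Lambda'$ has finite index in $\bL$. Put $I:=\bL/\Lambda'$. Then $I^\perp=\bL^*/\Lambda'$, and $I^\perp/I=H(D)\cong H(K)$.

Since $I^\perp$ has odd order, each of its elements is represented by a vector $\xi\in\LR'$ that is characteristic for $\Lambda$. The Goeritz function of $(D',\xi)$ is the restriction of that of $(D,\xi)$. Lemma~\ref{lem:restrict}(1) and Proposition~\ref{prop:dprops} give $d(K,\xi)\leq d(K',\xi)$. The same argument for the mirror diagrams gives $-d(K,\xi)\leq-d(K',\xi)$.
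\end{proof}

\begin{thm}[\emph{Concordance property}]\label{thm:concordance}
If $K$ is slice, then $d(K,-)$ vanishes on a subgroup $M\subset H(K)$ with $M=M^\perp$. In particular, $\delta$ is a homomorphism from the concordance group to $\bQ$.
\end{thm}

\begin{proof}
Order the critical points of a concordance from $K$ to the unknot as follows: births, the saddles that fuse the new circles to $K$, the other saddles, deaths. The middle level is a knot $K'$ to which Lemma~\ref{lem:ribbon} applies from both ends. The unknot gives a subgroup $M'=M'^\perp$ of $H(K')$ on which $d(K',-)$ vanishes, and $K$ gives a subgroup $I$. Let $M$ be the image of $M'\cap I^\perp$ in $I^\perp/I$. Then $d(K,-)$ vanishes on $M$. Moreover $M^\perp$ is the image of $(M'+I)\cap I^\perp=(M'\cap I^\perp)+I$, which is $M$. The last claim follows since $0\in M$ and $\delta$ is additive. It takes rational values by~\eqref{eq:vertices}.
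\end{proof}

\subsection{Definite forms}

Combining Theorem~\ref{thm:concordance} with~\eqref{eq:definite} gives the following.

\begin{cor}\label{cor:defect}
If a diagram of a knot $K$ has a positive definite Goeritz form, then its defect $\min\{Q(\xi)\mid\xi\in\Lambda\text{ characteristic}\}-r$ equals $4\delta(K)$. It therefore depends only on the concordance class of $K$, and $K$ has infinite order if it is non-zero.
\end{cor}

\begin{exe}
Let $\Gamma$ be a chain of eleven vertices of weight $2$, with a vertex of weight $3$ attached to the fifth. Up to mirroring, $D_\Gamma$ represents the pretzel knot $P(-3,5,7)$. It has trivial Alexander polynomial, and so it is topologically slice by Freedman's theorem. The lattice is unimodular. It is spanned in $\bR^{12}$ by the vectors $e_j-e_{j+1}$ and $\frac12(-e_1-\dots-e_5+e_6+\dots+e_{12})$. The vector $2e_1$ is characteristic of norm $4<12$. We recover the known fact that this knot has infinite order in the smooth concordance group.
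\end{exe}

Elkies~\cite{elkies} proved that a positive definite unimodular lattice of rank $n$ is isometric to $\bZ^n$ if all its characteristic vectors have norm at least $n$. We use this as in~\cite{OS03}.

\begin{cor}[\emph{Donaldson's obstruction}]\label{cor:embedding}
Every positive definite Goeritz lattice of a slice knot embeds in the standard lattice of the same rank.
\end{cor}

\begin{proof}
The preimage of $M$ in $\Lambda^*$ is a unimodular lattice containing $\Lambda$. Any characteristic vector $\xi$ of it is characteristic for $\Lambda$, and its class lies in $M$. By~\eqref{eq:definite} we have $Q(\xi)\geq r$.
\end{proof}

This corollary is the only input from gauge theory in Lisca's proof of the slice--ribbon conjecture for two-bridge knots~\cite{lisca}.

\begin{thm}[Cf. \cite{donaldson}]\label{thm:donaldson}
Let $Z$ be the double cover of $S^4$ branched along a closed connected surface, orientable or not. If the intersection form of $Z$ is definite, then it is diagonalizable.
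\end{thm}

\begin{proof}
Present the surface by an unlink $L_0$ with bands whose surgery gives an unlink $L_1$, both unlinks being capped by trivial discs. Say $L_1$ has $k+1$ components. Since the surface is connected, undoing a suitable set of $k$ surgeries turns $L_1$ into a knot $K$. Lemma~\ref{lem:bands} gives lattices $\Lambda_1\subset\Lambda_K\subset\Lambda_0$. The lattices $\bL_0$ and $\bL_1$ are unimodular. The lattice $\Lambda_K$ is non-degenerate, so it embeds in $\bL_0$. Let $J\subset\bL_0$ be the primitive closure of the radical of $\Lambda_1$, which has rank $k$. Taking orthogonal complements in $\bL_0$, we have a splitting of unimodular lattices
\[
J^\perp/J=\bL_1\oplus\Omega,\qquad \Omega:=\Lambda_1^\perp/J .
\]

We claim that $\Omega$ is the intersection form of $Z$, up to sign. Let $B_j$ be the double cover of $B^4$ branched along the pushed-in white surface of $L_j$. It is simply connected, with intersection form $\Lambda_j$~\cite{GL}. The white surface of $L_0$ is that of $L_1$ with the bands added. So $B_0$ is the union of $B_1$ and the double cover of the band cobordism, and the inclusion induces $\Lambda_1\subset\Lambda_0$. Capping $L_0$ with trivial discs adds $3$- and $4$-handles to $B_0$, and gives a closed manifold $Z_0$ with form $\bL_0$. Let $Z^\circ$ be the complement of the interior of $B_1$ in $Z_0$. The image of $H_2(Z^\circ;\bZ)$ in $\bL_0$ is the kernel of the map to $H_2(B_1,\partial B_1;\bZ)=\operatorname{Hom}(\Lambda_1,\bZ)$, which is $\Lambda_1^\perp$. Since $Z$ is obtained from $Z^\circ$ by adding $3$- and $4$-handles, its form is that of $Z^\circ$ modulo the radical. This proves the claim. After mirroring, we can assume that $\Omega$ is positive definite, of rank $n$.

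Let $\eta\in\Omega$ and $\xi_1\in\bL_1$ be characteristic, and lift $\xi_1+\eta$ to $\xi\in J^\perp$. The map $\lambda\mapsto Q(\lambda)-Q(\xi,\lambda)\bmod2$ is linear and vanishes on $J^\perp$. So after adding an element of $J$, the vector $\xi$ is characteristic for $\bL_0$. Let $F$ be its Goeritz function, and let $F_K$ and $F_1$ be the restrictions of $F$ to the spans of $\Lambda_K$ and $\Lambda_1$. Then
\[
F_1=F_{\xi_1}+\kappa,\qquad \kappa:=\tfrac14\bigl(Q(\eta)-n\bigr).
\]
Correction terms of unlinks vanish, so $\mm(F)=0$ and $\mm(-F_1)=-\kappa$. Over $\bR$, the form $\Lambda_K$ is the sum of $\bL_1$ and $k$ hyperbolic planes, and $\bL_0$ is the sum of $\Lambda_K$ and $\Omega$. Hence Lemma~\ref{lem:restrict}(1) applies to $F$ and $F_K$, and Lemma~\ref{lem:restrict}(2) applies to $-F_K$ and $-F_1$. With Lemma~\ref{lem:viterbo} we obtain
\[
0=\mm(F)\leq\mm(F_K)=-\mm(-F_K)\leq-\mm(-F_1)=\kappa .
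\]
Thus $Q(\eta)\geq n$, and we conclude by the theorem of Elkies.
\end{proof}

\section{The slice genus}\label{sec:genus}

We now take into account the involution of Section~\ref{ssec:orient}. The argument follows the pattern of Murasugi's proof~\cite{murasugi} that the signature bounds the slice genus $g_4$.

\subsection{The Borsuk--Ulam index}

For a space $X$ with an involution, let $\ind X$ be the least $k\geq0$ such that the $k$-th power of the generator of $H^1(B\bZ/2;\bZ/2)$ vanishes in the Borel cohomology of $X$. It has the following standard properties (see~\cite{FR}).
\begin{itemize}
\item[(I1)] An equivariant map $X\to X'$ gives $\ind X\leq\ind X'$, with equality if it is a homotopy equivalence.
\item[(I2)] If $A$ and $B$ are invariant and open, then $\ind(A\cup B)\leq\ind A+\ind B$.
\item[(I3)] We have $\ind\emptyset=0$ and $\ind\Sigma X=\ind X+1$. In particular, the antipodal sphere $S^{k-1}$ has index $k$.
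\item[(I4)] A symmetric open subset of $\bR^r\setminus\{0\}$ contains a symmetric compact set of the same index.
\end{itemize}

\begin{defn}
For a connected diagram $D$ of an oriented link $L$, we put
\[
\vartheta(L):=\ind\bigl\{x\in\LR\mid F_w(x)<F_w(w/2)\bigr\}+\frac{\mu-r}{2}.
\]
\end{defn}

By~\eqref{eq:fixedvalue}, and since $r=\sig Q+2i+\nu(L)$, we can rewrite this as
\[
\vartheta(L)=\bigl(\ind X_{-\sigma(L)/4}(D,w)-i(D)\bigr)-\frac{\sigma(L)+\nu(L)}{2}.
\]
By Theorem~\ref{thm:invariance}, (I1) and (I3), the first term is the same for all diagrams, connected or not. So $\vartheta$ is a link invariant, and the $k$-component unlink has $\vartheta=(1-k)/2$.

\begin{rem}
The set $X_c$ contains a symmetric sphere $S^{i-1}$, so $\vartheta(K)\geq-\sigma(K)/2$ for every knot. If $E=E_+$, then $F_w$ is convex and equality holds.
\end{rem}

\subsection{Genus bounds}

\begin{lem}\label{lem:bandtheta}
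An oriented band surgery changes $\vartheta$ by at most $1/2$. If $K$ bounds an oriented ribbon surface of genus $g$, then $\vartheta(K)\leq g$.
\end{lem}

\begin{proof}
Take $D$ and $D'$ as in Lemma~\ref{lem:bands}, so that $\mu'=\mu$ and $r'=r-1$. If $X$ is the set in the definition of $\vartheta$, then $X'$ is its intersection with the hyperplane $\LR'$, which passes through $w/2$. Now $X$ is covered by an invariant tubular neighbourhood of $X'$ and by $X\setminus X'$, and the latter maps equivariantly to $S^0$. Thus $\ind X'\leq\ind X\leq\ind X'+1$, which gives the first claim. A ribbon surface of genus $g$ with $k$ discs has $2g+k-1$ bands, which gives the second.
\end{proof}

We write $-K$ for the reversed mirror of $K$. Reversing the orientation replaces $w$ by $-w$, and does not affect $\vartheta$.

\begin{lem}\label{lem:sumtheta}
For knots $K_1$ and $K_2$ we have $\vartheta(K_1)\leq\vartheta(K_1\#K_2)+\vartheta(-K_2)$.
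\end{lem}

\begin{proof}
Translate the functions $F_w$ of the two knots, and subtract constants, to obtain even functions $F_1$ and $F_2$ that vanish at the origin. We must show that
\[
\ind\{F_1<0\}+r_2\leq\ind\{F_1\oplus F_2<0\}+\ind\{F_2>0\}.
\]
Take a compact set $A\subset\{F_1<0\}$ as in (I4), a round ball $B_1\supset A$ centred at the origin, and a bound $b\geq F_1$ on $B_1$.

Write $F_2=|y_+|^2-|y_-|^2+\varphi$, where $\varphi$ has Lipschitz constant $C$. Let $\tau:\bR\to[0,1]$ be continuous, equal to $0$ below $C+1$ and to $1$ above $C+2$. The map
\[
f(y):=y+\tau(|y|)\,\frac{(y_+,-y_-)}{|y|}
\]
is odd and continuous, and it satisfies
\[
F_2(f(y))-F_2(y)\geq\tau(|y|)\,(2|y|-1-C)\geq0 .
\]
Choose a ball $B_2$ centred at the origin, so large that this difference exceeds $b$ on $\partial B_2$.

Consider $T:=(A\times B_2)\cup(B_1\times\partial B_2)$. Coning $A$ to the origin of $B_1$ gives an equivariant map $\Sigma^{r_2}A\to T$, so $\ind T\geq\ind A+r_2$. At a point of $T$ where $F_1+F_2\geq0$, we have either $F_2>0$, or $F_2\geq-b$ and $y\in\partial B_2$. In both cases $F_2(f(y))>0$. So $T$ is covered by $\{F_1\oplus F_2<0\}$ and by an invariant open set that maps equivariantly to $\{F_2>0\}$. We conclude by (I1) and (I2).
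\end{proof}

\begin{thm}[\emph{Genus bound}]\label{thm:genus}
If there is a connected oriented cobordism of genus $g$ between knots $K_0$ and $K_1$, then $|\vartheta(K_0)-\vartheta(K_1)|\leq g$. In particular, $\vartheta$ is a concordance invariant and $|\vartheta(K)|\leq g_4(K)$.
\end{thm}

\begin{proof}
Suppose $K$ bounds a surface of genus $g$ in $B^4$. Ordering its critical points, we find a ribbon concordance from $K$ to a knot $K'$ that bounds a ribbon surface of genus $g$. Since $K\#-K$ is ribbon, so is $J:=K'\#-K$. Moreover $K\#J=K'\#(K\#-K)$ bounds a ribbon surface of genus $g$. By Lemmas~\ref{lem:sumtheta} and~\ref{lem:bandtheta},
\[
\vartheta(K)\leq\vartheta(K\#J)+\vartheta(-J)\leq g+0 .
\]
In general we get $\vartheta(K_0)-\vartheta(K_1)\leq\vartheta(K_0\#-K_1)\leq g$, and we conclude by symmetry.
\end{proof}

\begin{prop}\label{prop:positive}
If $K$ has a positive diagram with $n$ crossings and $s$ Seifert circles, then $\vartheta(K)=g_4(K)=(n-s+1)/2$. In particular, the torus knot $T(a,b)$ has slice genus $(a-1)(b-1)/2$.
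\end{prop}

\begin{proof}
In a positive diagram, $\ell_e(w/2)=\pm1/2$ for $e\in E_+$ and $\ell_e(w/2)=0$ for $e\in E_-$. So $\mu=|E_+|$. The function $t^2+p(t)$ is affine near $\pm1/2$ and equals $|t|$ near $0$. By symmetry the linear terms cancel, so that for small $x$
\[
F_w(w/2+x)-F_w(w/2)=-\sum_{e\in E_-}|\ell_e(x)| .
\]
Let $k$ be the rank of the forms $\ell_e$ with $e\in E_-$. The right side is negative on a small sphere $S^{k-1}$ in a complement of their common kernel. Hence $\vartheta(K)\geq k+(|E_+|-r)/2$.

The graph $(V,E_-)$ has $r+1-k$ components and first Betti number $|E_-|-k$. The Seifert circles bound a regular neighbourhood of it, so $s=r+1+|E_-|-2k$. Therefore $\vartheta(K)\geq(n-s+1)/2$. This is the genus of Seifert's surface, and we conclude by Theorem~\ref{thm:genus}.
\end{proof}

\section{A spectral sequence from odd Khovanov homology}\label{sec:spectral}

We rewrite lattice homology as the cohomology of a line bundle, and we filter it by the cube of resolutions. A surgery triangle for N\'emethi's theory appears in~\cite{greene}, and line bundles attached to linking matrices are used in~\cite{GKMP}. Throughout this section $D$ is connected, $Q$ is non-degenerate, and $R:=\bZ[U]/(U^N)$.

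\subsection{Toric description}

We use Mumford's construction~\cite{mumford}. For a simplex $\tau$ of $\cT$, consider the monoid of integral affine functions on $\LR$ that are non-negative on $\tau$. Let $A_\tau$ be its monoid ring modulo $U^N$, where $U$ stands for the constant function $1$. The schemes $\operatorname{Spec}A_\tau$ glue to a toric scheme $\widetilde Y$ over $R$. The lattice $\Lambda$ acts freely on it, commuting with the torus $\Lambda\otimes\mathbb G_m$. We write $Y=Y_V$ for the quotient, so that a sheaf on $Y$ is a $\Lambda$-equivariant sheaf on $\widetilde Y$.

For $|V|=2$ the quotient is the Tate curve $C$ modulo $U^N$. We write $z$ for its torus coordinate and $o$ for its origin $z=1$. In general $\ell_e$ induces a map $z_e:Y\to C$, and we put
\[
\cL:=\bigotimes_{e\in E}z_e^*\,\cO_C(-\ep_e\,o).
\]

\begin{lem}\label{lem:toric}
Write $\Lambda^\vee:=\operatorname{Hom}(\Lambda,\bZ)$.
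\begin{enumerate}
\item We have $H^j(Y,\cL)\cong\HL^N_{r-j-i}(L)$.
\item The constants induce an isomorphism $R\otimes\bigwedge\Lambda^\vee=H^*(\Lambda;R)\cong H^*(Y,\cO)$.
\item If $e$ joins distinct vertices, then $z_e^{-1}(o)$ is a Cartier divisor isomorphic to $Y_{V/e}$, compatibly with all the maps $z_f$.
\end{enumerate}
\end{lem}

\begin{proof}
The affine charts $\operatorname{Spec}A_\tau$ intersect as the simplices do. So the cohomology of a quasi-coherent sheaf on $\widetilde Y$ is computed by cochains on the dual cell decomposition of $\cT$. As $\Lambda$ permutes the simplices freely, the cohomology on $Y$ is computed by the invariant cochains. This complex has one summand for each $\tau$ modulo $\Lambda$, given by the sections on $\operatorname{Spec}A_\tau$ placed in degree $r-\dim\tau$. Its differential is the simplicial boundary.

For (1), consider the theta function $\sum_m(-1)^mU^{m(m-1)/2}z^m$. It is a section of the toric line bundle given by $\beta/2$, it is invariant up to sign under the deck group, and by the triple product formula its divisor is the preimage of $o$. So the sections of $\cL$ on $\operatorname{Spec}A_\tau$ have a $\bZ$-basis given by the functions
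\[
\psi=-\tfrac12\sum_e\ep_e\,\beta\circ\ell_e+(\text{integral affine function}),\qquad 0\leq\min_\tau\psi<N,
\]
and $\Lambda$ acts by translating these functions, up to sign. The functions of this shape are exactly the $(c-F_\xi)/2$ with $\xi$ characteristic and $c\in F_\xi(0)+2\bZ$. Since $Q$ is non-degenerate, $\Lambda$ acts freely on the vectors $\xi$. So we can fix one $\xi$ in each class and let $\tau$ range over all of $\cT$. For each $(\xi,c)$ we obtain the chains of the full subcomplex on $\{F_\xi\leq c\}$, relative to that on $\{F_\xi\leq c-2N\}$. This proves (1).

For (2), the functions $\psi$ are affine. The constant ones give the chains of $\LR/\Lambda$ with coefficients in $R$. A non-constant one gives the chains of a pair of nested half-spaces, modulo the translations fixing $\psi$, and this is acyclic.

For (3), the preimage under $z_e$ of the smooth locus $\mathbb G_m\subset C$ comes from the simplices in the hyperplanes $\ell_e\in\bZ$. These hyperplanes form one $\Lambda$-orbit. So the preimage is $\mathbb G_m\times Y_{V/e}$, and $z_e$ is the first projection.
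\end{proof}

\subsection{The cube of resolutions}

On $C$, let $\rho:\cO\to\cO_o$ be the restriction. Let $\gamma:\cO_o\to\cO[1]$ be the connecting map of $0\to\cO\to\cO(o)\to\cO_o\to0$. Since $H^1(\cO(o))=0$, we can trivialize the quotient so that $\gamma\rho$ is the standard generator of $H^1(C,\cO)$. As $o$ is a smooth point, $\rho\gamma$ generates $\operatorname{Ext}^1(\cO_o,\cO_o)\cong R$, and its square is zero.

In the derived category, $\cO(-\ep o)$ is an extension of an object $P_0$ by an object $P_1$, with a connecting map $\partial:P_0\to P_1[1]$. We also have a map $\bar\partial:P_1\to P_0$. They are given by
\[
\begin{array}{c|cccc}
 & P_0 & P_1 & \partial & \bar\partial\\ \hline
\ep=-1 & \cO_o & \cO & \gamma & \rho\\
\ep=+1 & \cO & \cO_o[-1] & \rho & \gamma[-1]
\end{array}
\]
Pulling back and taking the tensor product, we obtain a filtration of $\cL$ by the cube $\{0,1\}^E$. We label a vertex of the cube by the set $S\subset E$ of crossings where the resolution joins the black corners. The corresponding graded piece is
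\[
K_S[-|S\cap E_+|],\qquad K_S:=\bigotimes_{e\in S}z_e^*\cO_o,
\]
where all functors are derived. Let $M_S$ be its cohomology. We obtain a spectral sequence that converges to $H^*(Y,\cL)$ and has first page $\bigl(\bigoplus_SM_S,\sum_e\partial_e\bigr)$.

The maps $\partial_e$ are odd, the maps $\bar\partial_e$ are even, and maps attached to different crossings supercommute. Let $a_e$ be the odd operator on $M_S$ given by $\bar\partial_e\partial_e$ or $\partial_e\bar\partial_e$, whichever is defined. Up to a sign that depends only on $\ep_e$ and on the resolution at $e$, it is the product with $\ell_e\in H^1(Y,\cO)$ if $e\notin S$, and it is $\iota_e:=z_e^*(\rho\gamma)$ if $e\in S$.

Let $W_S$ be the reduced $H_0$ of the union of the circles of the resolution $S$. As $D$ is connected, $W_S$ is generated by the differences of the two strands at each crossing.

\begin{lem}\label{lem:vertex}
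The module $M_S$ is free of rank one over $R\otimes\bigwedge W_S$, with generator in degree $|S\cap E_+|-b_1(V,S)$. The difference of the strands at $e$ acts as $a_e$, for an order of the strands that is determined locally by the orientation of $e$.
\end{lem}

\begin{proof}
The black part of the resolution retracts to the graph $(V,S)$. So the Mayer--Vietoris sequence and Alexander duality in $S^2$ give
\[
W_S\cong\widetilde H_0(V,S)\oplus H^1(V,S).
\]
The difference at $e$ corresponds to $\ell_e$ if $e\notin S$, and to the cochain dual to $e$ if $e\in S$.

Let $T$ be a spanning forest of $(V,S)$. By Lemma~\ref{lem:toric}(3), $K_T$ is the structure sheaf of $Y_{V/T}$. Its cohomology is $R\otimes\bigwedge\widetilde H_0(V,S)$ by Lemma~\ref{lem:toric}(2). For $e\in S\setminus T$, the map $z_e$ is constant equal to $o$ on $Y_{V/T}$. There $z_e^*\cO_o$ becomes $\cO\oplus\cO[1]$, with $\rho$ the inclusion and $\gamma$ the projection. So $M_S$ is free of rank one over the exterior algebra on $\widetilde H_0(V,S)$ and the $\iota_e$ for $e\in S\setminus T$, with generator in the stated degree.

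It remains to check the relations of $H^1(V,S)$, namely
\begin{equation}\label{eq:cut}
\sum_{e\in S}\ell_e(\lambda)\,\iota_e=0\quad\text{on }M_S,\qquad\text{for all }\lambda\in\Lambda .
\end{equation}
Over the dual numbers $R[\epsilon]$, the point $\lambda\otimes(1+\epsilon)$ of the torus gives an automorphism of $Y$. Through $z_e$, it covers multiplication by $1+\ell_e(\lambda)\epsilon$ on $C$. Pulling back $K_S[\epsilon]$ by it gives a first order deformation of $K_S$. Moving the point $o$ generates $\operatorname{Ext}^1(\cO_o,\cO_o)$, so by the Leibniz rule the class of this deformation is a unit times the left side of~\eqref{eq:cut}. Since we pulled back by an automorphism, every cohomology class of $K_S$ lifts to the deformation. Therefore this class acts as zero.
\end{proof}

Recall from~\cite{ORS} that the reduced odd Khovanov complex is $\bigoplus_S\bigwedge W_S$. A merge acts by the projection. A split acts by a lift followed by left multiplication by the difference of the two new circles, ordered by an arrow at the crossing. These maps are multiplied by signs that make every face anticommute. There is one kind of face on which both composites vanish: either crossing splits one circle in two, and the other crossing merges them again. According to the arrows, such a face has type X or type Y, and reversing one arrow exchanges the types. The product of the four signs must be $+1$ on all faces of one type and $-1$ on all faces of the other. The two choices give isomorphic homology (\cite[Lemma~2.4]{ORS}, see also \cite[Theorem~2]{MW}).

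\begin{prop}\label{prop:firstpage}
The complex $\bigl(\bigoplus_SM_S,\sum_e\partial_e\bigr)$ is isomorphic to the reduced odd Khovanov complex of $D$ over $R$, for one of these two choices.
\end{prop}

\begin{proof}
Let $W_S$ act on the right by $m\cdot a:=(-1)^{|m|}am$, and identify $M_S$ with $R\otimes\bigwedge W_S$ by choosing a homogeneous generator. Then $\partial_e$ and $\bar\partial_e$ commute with the right action of $a_f$ for $f\neq e$. Choose the arrow at $e$ so that the ordered difference in the $1$-resolution is $a_e$.

Consider an edge of the cube, joining $S$ and $S\cup\{e\}$. One of the maps $\partial_e,\bar\partial_e$ goes towards the resolution with fewer circles. If $e$ joins two components of $(V,S)$, this map is induced by $\rho$, and otherwise it is induced by $\gamma$. By the description in the proof of Lemma~\ref{lem:vertex}, it is surjective in both cases. It kills the image of $a_e$, since $a_e$ vanishes on its target. So it is a unit times the merge map. Following it by the opposite map gives $a_e$, so the opposite map is a unit times the split map. Thus each $\partial_e$ is the map of~\cite{ORS} times a unit of $R$. These units form a $1$-cochain on the cube. Since the cube is contractible, it suffices to show that its coboundary is that of a sign assignment, for we can then rescale the generators.

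On a face where the composites do not vanish, they send the generator to a member of a basis. So the coboundary is determined by $\partial_e\partial_f=-\partial_f\partial_e$, and it has the required value.

Consider now a face of type X or Y. Its two surgery arcs lie on opposite sides of the circle, so we can assume $\ep_e=-1$ and $\ep_f=+1$. The source is $S\cup\{e\}$, and the middle vertices are $S$ and $S\cup\{e,f\}$. The edges $e$ and $f$ join the same two components of $(V,S)$. Choose generators $m\in M_S$ and $m'\in M_{S\cup\{e,f\}}$ such that $\bar\partial_em=\bar\partial_fm'$ is the generator $m_0$ of the source. Then $\partial_em_0=a_em$ and $\partial_fm_0=a_fm'$, and $m$ and $m'$ have the same parity. So the two splits carry the same unit, and the coboundary is the unit $\kappa$ defined by $\partial_fm=\kappa\,\partial_em'$. Applying $\bar\partial_e$ gives
\[
a_fm'=\partial_f\bar\partial_em=\bar\partial_e\partial_fm=\kappa\,a_em' .
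\]
Apply~\eqref{eq:cut} to the indicator function of one of the two components. It gives $\iota_f=-\iota_e$ if $e$ and $f$ point in the same direction, and $\iota_f=\iota_e$ otherwise. So $\kappa$ is a sign independent of the face in the first case, and the opposite sign in the second. Up to an orientation preserving homeomorphism of $S^2$, there is only one way to join two circles by two disjoint arcs $e,f$ pointing in the same direction. Hence the first case is one of the types X and Y, and the second case is the other.
\end{proof}

\begin{thm}[\emph{Spectral sequence}]\label{thm:spectral}
Let $L$ be a link of non-zero determinant. For each $N\geq1$ there is a spectral sequence of $\bZ[U]/(U^N)$-modules
\[
E_2=\Kh\bigl(L;\bZ[U]/(U^N)\bigr)\ \Longrightarrow\ \HL^N(L).
\]
Homological degree $h$ and quantum degree $q$ contribute to the degree $g=(q+\sigma(L))/2-h$, where the unknot is normalized to lie in $q=0$.
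\end{thm}

\begin{proof}
The first claim follows from Lemma~\ref{lem:toric}(1) and Proposition~\ref{prop:firstpage}. By definition, an element of exterior degree $k$ at the vertex $S$ has
\[
q-2h=\operatorname{rank}W_S-2k-|S\cap E_+|-|E_-\setminus S|+n_+ .
\]
We have $\operatorname{rank}W_S=r-|S|+2b_1(V,S)$. By Lemma~\ref{lem:vertex}, the cohomological degree of this element is $j=k+|S\cap E_+|-b_1(V,S)$. Hence $q-2h=r+\mu-2j$. Since $g=r-j-i$ and $\sigma(L)=r-2i-\mu$, this equals $2g-\sigma(L)$.
\end{proof}

\end{document}
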